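\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\rad}{\mathrm{rad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Radial scattering at every energy]{Scattering of all radial solutions of the 3D Gross-Pitaevskii equation in the energy space}
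\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every radial finite energy solution of the 3D Gross-Pitaevskii equation scatters to a solution of the equation linearized at the constant state, as conjectured by Guo, Hani and Nakanishi. No smallness, decay or extra regularity is assumed. We also show that the scattering data give a homeomorphism from the whole radial energy space onto the radial energy space of the linearized equation. The main ingredient is a virial identity that has a sign at every amplitude, even where the solution vanishes. It comes from a higher conservation law of the one dimensional equation. We use it to show that the constant state carries the only invariant measure of the radial flow.
\end{abstract}

\maketitle

\section{Introduction}

The Gross-Pitaevskii (GP) equation
\begin{equation}\label{GP}
iu_t+\Delta u+(1-|u|^2)u=0,\qquad u:\R\times\R^3\to\mathbb{C},
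\end{equation}
with $|u|\to1$ at spatial infinity, models a condensate or a superfluid filling the whole space. Its Hamiltonian and its energy space are
\[
E(u)=\frac12\int_{\R^3}|\nabla u|^2dx+\frac14\int_{\R^3}(|u|^2-1)^2dx,\qquad X_0=\{u\in H^1_{loc}:E(u)<\infty\}.
\]
Each $u\in X_0$ has the form $\alpha(1+w)$ with $|\alpha|=1$ and $w\in\dot H^1\subset L^6$. By G\'erard's theorem \cite{G}, every datum in $X_0$ generates a unique global solution in $C(\R,X_0)$, which conserves $E$ and $\alpha$. We always take $\alpha=1$. The flow is then continuous for the complete metric
\[
d(u,\tilde u)=\|\nabla u-\nabla\tilde u\|_2+\big\||u|^2-|\tilde u|^2\big\|_2 .
\]

Two kinds of long time behavior are known. The first is a traveling wave $U_c(x-ct)$. Such waves were computed by Jones and Roberts \cite{JR}, and they exist for all $0<|c|<\sqrt2$ by a theorem of Mari\c{s} \cite{M}. The second is dispersion according to the linearization of \eqref{GP} at $u=1$,
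\begin{equation}\label{lin}
\p_ta=-\Delta b,\qquad \p_tb=-(2-\Delta)a,\qquad (a,b)\in X_1=H^1\times\dot H^1 .
\end{equation}
Jin, Lin and Zeng \cite{JLZ}, continuing \cite{LWZ}, described the flow near an unstable traveling wave by means of invariant manifolds in $X_0$. They recall numerical evidence \cite{BR} that an orbit which leaves such a wave either approaches a stable one or scatters to a constant. Behind this picture is a basic global question: are traveling waves the only obstruction to scattering? A large solution could conceivably form a long-lived cavity, or another oscillating localized state.

The radial class contains no traveling waves, so there the question is whether all solutions scatter. Guo, Hani and Nakanishi \cite{GHN} proved this for small energy and conjectured that smallness is not needed. We prove their conjecture. Let $\CX$ be the set of radial $u\in X_0$ with $\alpha=1$.

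\begin{theorem}\label{T:main}
Let $u$ solve \eqref{GP} with $u(0)\in\CX$. There is a unique radial solution $(a_+,b_+)\in C(\R,X_1)$ of \eqref{lin} such that
\begin{equation}\label{scat}
\big\|\nabla u(t)-\nabla(a_++ib_+)(t)\big\|_2+\big\||u(t)|^2-1-2a_+(t)\big\|_2\to0\quad\text{as }t\to+\infty.
\end{equation}
Moreover $E(u)=\frac12\|\nabla a_+\|_2^2+\|a_+\|_2^2+\frac12\|\nabla b_+\|_2^2$. The analogous statements hold as $t\to-\infty$.
\end{theorem}

\begin{theorem}\label{T:wave}
The map $u(0)\mapsto(a_+,b_+)(0)$ is a homeomorphism from $\CX$ onto $H^1_{\rad}\times\dot H^1_{\rad}$.
\end{theorem}

Thus the radial flow of \eqref{GP} is globally conjugate to that of \eqref{lin}. In particular, it has no breathers.

\begin{corollary}\label{C:breather}
A solution in $\CX$ whose forward orbit is precompact is identically $1$.
\end{corollary}

Scattering for \eqref{GP} was first studied by Gustafson, Nakanishi and Tsai. They treated small data in dimensions four and higher \cite{GNT1}, final state problems in dimensions two and three \cite{GNT2}, and small localized data in dimension three \cite{GNT3}. They also showed in \cite{GNT3} that every finite energy solution of \eqref{lin} is the asymptotic state of at least one solution of \eqref{GP}. Conjecture 1.4 of that paper asserts scattering, and the homeomorphism property, below the least energy of a traveling wave. Theorems \ref{T:main} and \ref{T:wave} establish both assertions for radial data with no bound on the energy. The result of \cite{GHN} is for small data, but it also covers nonradial data with some angular regularity. Our theorems say nothing about nonradial solutions, and they give no rate of convergence.

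The difficulty for large data is that the usual monotonicity formula is missing. Write $r=|x|$, use primes for radial derivatives, and set
\[
q=|u|^2-1,\qquad j=\Im(\bar uu').
\]
The Morawetz identity of Lin and Strauss \cite{LS} involves the pressure $\frac12(|u|^4-1)$, which is negative where the fluid is depleted. For small solutions, its linear part can be removed with the help of the phase of $u$. Large solutions may vanish, and then there is no phase.

We replace the momentum density $j$ by $\Im(\bar u'u'')+\frac32qj$. In one dimension this is a conserved density, namely a combination of the second and fourth densities of the Zakharov-Shabat hierarchy \cite{ZS}. Its flux on constant states is $\frac14q^2(2q+3)\ge0$. For radial solutions in $\R^3$ the cancellation responsible for this conservation law survives, and the weight $r^2$ leads formally to
\begin{equation}\label{formal}
\frac{d}{dt}\int r^2\Big(\Im(\bar u'u'')+\frac32qj\Big)dx=V(u)\ge\frac34\int rq^2\,dx,
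\end{equation}
where
\begin{equation}\label{V}
V(u)=\int\Big[r\big(4|u''|^2+6q|u'|^2+3q'^2+3q^2+2q^3\big)-\frac{3q^2}{r}\Big]dx .
\end{equation}
The energy supplies neither the regularity nor the decay that \eqref{formal} requires. We therefore apply it to invariant measures, for which both can be proved. Let $\Omega(E_0)$ be the space of radial weak solutions with energy at most $E_0$, defined precisely in Subsection \ref{SS:Omega}.

\begin{theorem}\label{T:rigid}
For every $E_0>0$, the only Borel probability measure on $\Omega(E_0)$ that is invariant under time translations is the Dirac mass at $u\equiv1$.
\end{theorem}

This shows that every radial solution converges weakly to $1$ along some sequence of times. We then prove that one such sequence forces scattering, whatever the energy.

Several ingredients come from earlier work. The quadratic change of variables in Section \ref{S:coord}, and its local invertibility, are due to \cite{GNT2,GNT3}; it is also the starting point of \cite{GHN}. Deducing radial scattering from local smallness at one late time is an idea of Tao \cite{T}; see also \cite{DM}. The one dimensional smoothing and Strichartz bounds of Section \ref{S:linear} are of the type found in \cite{KPV}, and our $L^2_tL^\infty_x$ bound extends the radial wave estimate of \cite{KM}. Higher conserved quantities have served in the stability theory of one dimensional dark solitons \cite{GaP,HM}, and invariant measures were brought to soliton resolution, in a different way, in \cite{C}. To our knowledge, \eqref{formal} and its truncation in Section \ref{S:rigid} are new.

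Section \ref{S:coord} introduces coordinates near $u=1$, and Section \ref{S:linear} contains the linear estimates. The scattering criterion is proved in Section \ref{S:local}. Section \ref{S:rigid} proves Theorem \ref{T:rigid} and uses only Subsection \ref{SS:X} from the earlier sections. The other results are deduced in Section \ref{S:complete}. The computation of the virial identity is placed in the Appendix.

\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item $w=u-1=w_1+iw_2$, so that $q=2w_1+|w|^2$. Also $\bj=\Im(\bar u\nabla u)$.
\item $f\cdot g=\Re(\bar fg)$. For two solutions $u,\tilde u$, we write $[f]=f-\tilde f$ for the difference of corresponding quantities.
\item $K=(2-\Delta)^{-1}$ and $H=|\nabla|(2-\Delta)^{1/2}$.
\item $P_\lambda$, $\lambda\in2^{\mathbb Z}$, are smooth radial Littlewood-Paley projections, and $\lambda_-=\min(\lambda,1)$.
\item $L^pL^s=L^p_tL^s_x$. Integrals with respect to $dx$ are over $\R^3$.
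\item Implicit constants may depend on an upper bound $E_0$ for the energy.
\end{itemize}

\section{A coordinate system near the constant state}\label{S:coord}

\subsection{Structure of the radial energy space}\label{SS:X}
Radial functions satisfy
\begin{equation}\label{radSob}
r^{1/2}|f|\lesssim\|\nabla f\|_2,\qquad r|f|\lesssim\|f\|_{H^1}.
\end{equation}
If $u\in\CX$ and $E(u)\le E_0$, then
\begin{equation}\label{basic}
|u|\lesssim1+r^{-1/2},\qquad r|q|\lesssim1,\qquad\|qu\|_2\lesssim1 .
\end{equation}
The first bound is \eqref{radSob}, and it implies the second for $r\le1$. For $r\ge1$ use that $q$ is bounded in $H^1(\{r>1\})$. For the third, note that $|q|^3\lesssim q^2+|w|^6$ and $\|qw\|_2\le\|q\|_3\|w\|_6$.

We measure weak smallness by
\[
m(f)=\sup_{r>0}\frac{|f|}{1+1/r}.
\]
For radial $f$ we have $m(f)\lesssim\|\nabla f\|_2$. By \eqref{radSob} and the Arzel\`a-Ascoli theorem on annuli,
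\begin{equation}\label{mcompact}
f_n\text{ bounded in }\dot H^1_{\rad},\quad f_n\to f\text{ in }L^2_{loc}\quad\Longrightarrow\quad m(f_n-f)\to0 .
\end{equation}

Solutions of \eqref{GP} obey the local conservation laws
\begin{equation}\label{laws}
q_t=-2\dv\bj,\qquad\bj_t=-\nabla\big(q-\tfrac12\Delta q\big)-\dv\Pi,\qquad\Pi=2\Re(\nabla u\otimes\nabla\bar u)+\tfrac12q^2I .
\end{equation}
They hold in distributions at energy regularity, by mollification, because $qu\in L^\infty L^2$. Note that $\|\Pi\|_1\lesssim E(u)$.

\subsection{Normal form coordinates}

\begin{lemma}\label{L:K}
There is $C_0$ such that, for $\beta\in\{0,\frac5{12},\frac56\}$,
\begin{align}
m(K(fg))&\le C_0m(f)m(g),&\|r^\beta K(fg)\|_\infty&\le C_0m(f)\|r^\beta g\|_\infty,\label{K12}\\
\|K^{1/2}(fg)\|_2&\le C_0m(f)\|g\|_2,&\|r^{-\beta}K(fg)\|_2&\le C_0m(f)\|r^{-\beta}g\|_2.\label{K34}
\end{align}
\end{lemma}

\begin{proof}
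The kernel of $K$ is $e^{-\sqrt2r}/(4\pi r)$, and $|f|\le m(f)(1+1/r)$. So \eqref{K12} follows from $K(1+r^{-2})\lesssim1+r^{-1}$ and $K(r^{-\beta}+r^{-1-\beta})\lesssim r^{-\beta}$. By Hardy's inequality, $r^{-s}K^{1/2}$ and its adjoint are bounded on $L^2$ for $0\le s\le1$. This gives the first bound in \eqref{K34} and the boundedness of $r^{-\beta}Kr^{\beta-1}$. Finally $r^{-\beta}Kr^\beta$ is bounded, since $K$ is dominated by the maximal function and $r^{-2\beta}$ is an $A_2$ weight.
\end{proof}

We fix $\ep_0=1/(4C_0)$. We will also use that the Mikhlin multipliers $\nabla K^{1/2}$ and $\nabla|\nabla|^{-1}$ are bounded on $L^2(r^{\pm5/6}dx)$; see \cite{KW}.

Following \cite{GNT2,GNT3}, we associate with $u\in\CX$ the functions
\begin{equation}\label{z}
a=w_1+K|w|^2,\qquad b=w_2,\qquad z=(2-\Delta)^{1/2}a+i|\nabla|b .
\end{equation}
Since $(2-\Delta)a=-\Delta w_1+q$, the map $u\mapsto z$ is Lipschitz from $\CX$ to $L^2_{\rad}$.

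\begin{lemma}\label{L:coord}
\begin{enumerate}
\item Every $u\in\CX$ satisfies
\[
\|\nabla(w_1-a)\|_2+\|q-2a\|_2\lesssim m(w)\|\nabla w\|_2,\qquad m(w)\le m(a)+m(b)+C_0m(w)^2 .
\]
\item Let $u,\tilde u\in\CX$ have energy at most $E_0$, and let $m(w),m(\tilde w)\le\ep_0$. Then $d(u,\tilde u)\lesssim\|[z]\|_2$, and for $\beta\in\{0,\frac5{12}\}$,
\begin{gather*}
\|r^{-\beta}\nabla w\|_2\lesssim\|r^{-\beta}z\|_2,\\
\|r^{-\beta}\nabla[w]\|_2\lesssim\|r^{-\beta}[z]\|_2+\|[z]\|_2\big(\|r^{-\beta}z\|_2+\|r^{-\beta}\tilde z\|_2\big).
\end{gather*}
\item Every real radial pair $(a,b)\in X_1$ with $m(a)+m(b)\le\ep_0/2$ comes from some $u\in\CX$ with $m(w)\le\ep_0$ and $E(u)\lesssim\|(a,b)\|_{X_1}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{L:K} and the identities
\begin{equation}\label{ident}
w=a+ib-K|w|^2,\qquad\nabla(w_1-a)=-2K(w\cdot\nabla w),\qquad q-2a=-2K\dv(w\cdot\nabla w).
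\end{equation}

For (2), subtract to get
\begin{equation}\label{diffw}
[w]=[a]+i[b]-K\big((w+\tilde w)\cdot[w]\big).
\end{equation}
By the choice of $\ep_0$, the operator $g\mapsto K((w+\tilde w)\cdot g)$ has norm at most $\frac12$ for $m$ and for the weighted $L^2$ norms. The same is true of $g\mapsto2K(w\cdot g)$. Hence $m([w])\le2m([a]+i[b])\lesssim\|[z]\|_2$. The gradient bounds follow by absorption from the second identity in \eqref{ident} and from the gradient of \eqref{diffw}, whose one additional term is $K([w]\cdot\nabla(w+\tilde w))$. The absorbed terms are finite because $K$ maps $L^{3/2}$ into $L^2\cap L^6$. The third identity in \eqref{ident} and \eqref{K34} then bound $\|[q]\|_2$.

For (3), the map $w\mapsto a+ib-K|w|^2$ is a contraction on the radial functions with $m(w)\le\ep_0$. The iterates starting from $a+ib$ lie in $\dot H^1$, and \eqref{K34} bounds their gradients by $2\|\nabla(a+ib)\|_2$. So the fixed point lies in $\dot H^1$, and \eqref{ident} bounds $\|q\|_2$.
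\end{proof}

\subsection{Two forms of the GP equation}
The real and imaginary parts of \eqref{GP} read
\[
\p_tw_1=-\Delta b+qb,\qquad\p_tb=\Delta w_1-q-qw_1=-(2-\Delta)a-qw_1 .
\]
Using $\bj=\nabla b+w_1\nabla b-b\nabla w_1$ and \eqref{laws}, we find
\[
(2-\Delta)\p_ta=-\Delta\p_tw_1+q_t=-(2-\Delta)\Delta b-\dv\big(4w_1\nabla b+\nabla(|w|^2b)\big).
\]
Therefore, as in \cite{GNT3},
\begin{equation}\label{zeq}
z_t+iHz=i|\nabla|^{-1}\dv\Re G-K^{1/2}\dv\Im G,\qquad G=4w_1\nabla w+\nabla(|w|^2w).
\end{equation}
In the same variables, \eqref{lin} becomes $z_t+iHz=0$.

For every solution in $\CX$ we have
\begin{equation}\label{Gloc}
G\in L^1_{loc}(\R,L^2).
\end{equation}
Indeed, $|\nabla(qu)|\lesssim(1+|w|^2)|\nabla w|$ is bounded in $L^2+L^{6/5}$. The endpoint Strichartz estimate \cite{KT} gives $\nabla w\in L^2_{loc}L^6$, and so $w\in L^2_{loc}L^\infty$.

Equation \eqref{zeq} loses no derivatives, but the energy does not bound $G$ in $L^1_x$. The conservation laws have the opposite features. By \eqref{laws},
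\begin{equation}\label{Zeq}
Z=\tfrac12(2-\Delta)^{1/2}q-i|\nabla|^{-1}\dv\bj\qquad\text{solves}\qquad Z_t+iHZ=i|\nabla|^{-1}\dv\dv\Pi .
\end{equation}
From \eqref{ident} we get $z-Z=K^{1/2}\dv(w\cdot\nabla w)+i|\nabla|^{-1}\dv\Im(\bar w\nabla w)$. Thus \eqref{K34} yields, for each $\Lambda$,
\begin{equation}\label{zZ}
\|P_{\le\Lambda}(z-Z)\|_2\le C_\Lambda\,m(w)\|\nabla w\|_2 .
\end{equation}

\section{Linear analysis}\label{S:linear}

For functions on $J\times\R^3$, where $J$ is an interval, define
\begin{gather*}
\|f\|_\CA=\|r^{5/6}f\|_{L^{24/5}L^\infty},\qquad\|f\|_\CK=\|r^{-5/12}f\|_{L^{48/19}L^2},\\
\|f\|_\CB=\inf\big\{\|\alpha_1\|_{L^2}+\|\alpha_2\|_{L^{48/5}}:\ |f(t,x)|\le\alpha_1(t)+\alpha_2(t)r^{-5/12}\big\},\\
\|F\|_\CN=\inf\big\{\|F_1\|_{L^1L^2}+\|r^{5/12}F_2\|_{L^{48/29}L^2}:\ F=F_1+F_2\big\}.
\end{gather*}
The scattering norm is
\[
S(z;J)=\|z\|_\CK+\|K^{1/2}z\|_\CA+\sum_{f\in\{K^{1/2}z,\,|\nabla|^{-1}z\}}\Big(\|f\|_\CB+\sup_{t\in J}m(f(t))\Big).
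\]
It controls the corresponding norms of $a=\Re K^{1/2}z$ and $b=\Im|\nabla|^{-1}z$.

We recall from \cite[Lemma 2.1]{GNT3} the dispersive bound, combined here with Bernstein's inequality:
\begin{equation}\label{disp}
\|e^{-itH}P_\lambda f\|_\infty\lesssim\min\big(\lambda^3,\lambda_-^{1/2}|t|^{-3/2}\big)\|f\|_1 .
\end{equation}
Put $\kappa_\lambda(f)=\sup_{t\ge0}\|e^{-itH}P_\lambda f\|_\infty$. The goal of this section is the following.

\begin{proposition}\label{P:linear}
The following statements hold for radial functions.
\begin{enumerate}
\item $S(e^{-itH}f;\R)\lesssim\|f\|_2$, and $S(e^{-itH}P_{>\Lambda}f;\R)\lesssim\Lambda^{-1/8}\|f\|_2$ for $\Lambda\ge1$.
\item If $t_0\in J$ and $\zeta(t)=\int_{t_0}^te^{-i(t-s)H}F(s)ds$, then $S(\zeta;J)+\|\zeta\|_{L^\infty L^2}\lesssim\|F\|_\CN$.
\item Let $f_n$ be bounded in $L^2$. Suppose that $\kappa_\lambda(f_n)\to0$ for each $\lambda$, and that $\sup_n\kappa_\lambda(f_n)\le C\lambda^{7/3}$ for all $\lambda\le1$. Then $S(e^{-itH}f_n;[0,\infty))\to0$.
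\item If $f\in L^2$, then $S(e^{-itH}f;[T,\infty))\to0$ and $\kappa_\lambda(e^{-iTH}f)\to0$ as $T\to\infty$.
\end{enumerate}
\end{proposition}

A radial function has the representation
\begin{equation}\label{rep}
r\,e^{-itH}f=\int_0^\infty e^{-itH(k)}\sin(kr)g(k)\,dk,\qquad\|g\|_{L^2(dk)}\simeq\|f\|_2 .
\end{equation}
Here $H(k)=k\sqrt{2+k^2}$, $H'(k)\simeq1+k$ and $H''(k)\simeq\min(k,1)$. We begin with the only estimate that has no room at low frequencies.

\begin{lemma}\label{L:endpoint}
For radial $f$, we have $\||\nabla|^{-1}e^{-itH}f\|_{L^2L^\infty}\lesssim\|f\|_2$.
\end{lemma}

\begin{proof}
By density, let $g\in C_c^\infty(0,\infty)$. With $\omega=H(k)$ and $h=g/H'$,
\[
|\nabla|^{-1}e^{-itH}f=\int_0^\infty e^{-it\omega}\frac{\sin kr}{kr}h\,d\omega,\qquad\|h\|_{L^2(d\omega)}\lesssim\|f\|_2 .
\]
Write $\frac{\sin kr}{kr}=e^{-\sigma}+n(r,k)$, where $\sigma=H(k)/H(1/r)$. The term $e^{-\sigma}$ produces the Poisson integral of $\int e^{-it\omega}h\,d\omega$ at height $1/H(1/r)$. Its supremum in $r$ is bounded in $L^2_t$ by the maximal theorem.

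Since $H(k)/k$ increases, $\sigma\le kr$ when $kr\le1$ and $\sigma\ge kr$ when $kr\ge1$. Also $\sigma\le r\p_r\sigma\le2\sigma$. Hence $|n|\lesssim\min(kr,(kr)^{-1})$ and $|r\p_rn|\lesssim1$. Cut $n$ smoothly into pieces supported where $kr\simeq2^l$, and let $B_l(t,r)$ be their contributions. We use the classical inequality
\[
\sup_r|B_l|^2\le2\int_0^\infty|B_l|\,|r\p_rB_l|\,\frac{dr}r .
\]
The Cauchy-Schwarz inequality and Plancherel's theorem in $t$ give $\|B_l\|_{L^2L^\infty}^2\lesssim2^{-|l|}\|h\|_2^2$. Now sum over $l\in\mathbb Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:linear}]
Let $\|f\|_2\le1$ and $z_\lambda=e^{-itH}P_\lambda f$. We work on $J=\R$ or $J=[0,\infty)$, and put $\kappa=\|z_\lambda\|_{L^\infty(J\times\R^3)}\lesssim\lambda^{3/2}$.

\medskip\noindent{\it Step 1. Bounds at one frequency.}
By van der Corput's lemma, the one dimensional kernel of $e^{-itH}P_\lambda$ is $O((\lambda_-|t|)^{-1/2})$. The $TT^*$ argument and \eqref{rep} give $\|rz_\lambda\|_{L^4L^\infty}\lesssim\lambda_-^{-1/4}$. Hence, for $0<\beta<1$,
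\begin{equation}\label{Str}
\|r^\beta z_\lambda\|_{L^{4/\beta}L^\infty}\lesssim\lambda_-^{-\beta/4}\kappa^{1-\beta}.
\end{equation}
Also $m(z_\lambda)\lesssim\min(\kappa,\lambda^{1/2})$, since $|rz_\lambda|\lesssim\lambda^{1/2}$. For $K^{1/2}z_\lambda$ and $|\nabla|^{-1}z_\lambda$, these bounds hold with the extra factors $(1+\lambda)^{-1}$ and $\lambda^{-1}$, respectively. Taking $\beta=\frac56$ and $\beta=\frac5{12}$, we obtain
\begin{equation}\label{pieces}
\begin{gathered}
\|K^{1/2}z_\lambda\|_\CA\lesssim(1+\lambda)^{-1}\lambda_-^{-5/24}\kappa^{1/6}\lesssim\min(\lambda^{1/24},\lambda^{-3/4}),\\
\|K^{1/2}z_\lambda\|_\CB+\||\nabla|^{-1}z_\lambda\|_\CB\lesssim\lambda^{-1}\lambda_-^{-5/48}\kappa^{7/12},\\
m(K^{1/2}z_\lambda)+m(|\nabla|^{-1}z_\lambda)\lesssim\min(\lambda^{-1}\kappa,\lambda^{-1/2})\lesssim\min(\lambda^{1/2},\lambda^{-1/2}).
\end{gathered}
\end{equation}

Plancherel's theorem in $t$ gives $\|rz_\lambda(\cdot,r)\|_{L^2_t}\lesssim\min(1,\lambda r)(1+\lambda)^{-1/2}$. Therefore
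\[
\|r^{-s}z_\lambda\|_{L^2L^2}\lesssim\lambda^{s-1/2}(1+\lambda)^{-1/2},\qquad\tfrac12<s<\tfrac32 .
\]
If $19s+5\sigma=10$, H\"older's inequality yields
\begin{equation}\label{Kato}
\|z_\lambda\|_\CK\le\|r^{-s}z_\lambda\|_{L^2L^2}^{19/24}\|r^{-\sigma}z_\lambda\|_{L^\infty L^2}^{5/24}.
\end{equation}
With $\sigma=0$ we get $\|z_\lambda\|_\CK\lesssim\min(\lambda^{1/48},\lambda^{-3/8})$. With $\sigma=\frac1{20}$ we still have $s>\frac12$, and $\|r^{-\sigma}z_\lambda\|_2\lesssim L^{3/2-\sigma}\kappa+L^{-\sigma}$ for every $L>0$. So for fixed $\lambda$, $\|z_\lambda\|_\CK\to0$ as $\kappa\to0$.

\medskip\noindent{\it Step 2. Summation.}
For $\lambda\ge1$, Step 1 gives $S(z_\lambda;J)\lesssim\lambda^{-1/8}$. For $\lambda\le1$, all the bounds are summable except that for $\CB$. For $\CB$ we use Lemma \ref{L:endpoint}, applied to $f$ and to $|\nabla|K^{1/2}f$. This proves (1).

Under the hypotheses of (3), the second line of \eqref{pieces} is $O(\lambda^{37/144})$ for $\lambda\le1$. Thus $S(e^{-itH}P_\lambda f_n;[0,\infty))\lesssim\min(\lambda^{1/48},\lambda^{-1/8})$ uniformly in $n$. By Step 1 this quantity tends to zero for each $\lambda$, and (3) follows by dominated convergence.

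Statement (4) follows from \eqref{disp} and (3) when $\hat f\in C_c^\infty(\R^3\setminus\{0\})$, and then by density.

\medskip\noindent{\it Step 3. The nonhomogeneous estimate.}
Averaging over rotations, we may take $F_1$ and $F_2$ radial. The dual of the $\CK$ estimate gives $\|\int_{J'}e^{isH}F\,ds\|_2\lesssim\|F\|_\CN$ for every interval $J'\subset J$. This bounds $\|\zeta\|_{L^\infty L^2}$, and hence the terms involving $m$. The remaining norms are $\CK$, $\CA$ and $L^2L^\infty$, whose time exponents all exceed $48/29$. They are bounded by Step 2 and the Christ-Kiselev lemma \cite{CK}.
\end{proof}

\section{Local dynamics near the constant state}\label{S:local}

\subsection{Nonlinear estimates}
In this subsection $J$ is a compact interval, and $u,\tilde u$ are solutions in $\CX$ with energy at most $E_0$. By \eqref{Gloc} and Proposition \ref{P:linear}, $S(z;J)$ and $\|G\|_\CN$ are finite.

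\begin{lemma}\label{L:nonlin}
If $m(w),m(\tilde w)\le\ep_0$ on $J$ and $S(z;J),S(\tilde z;J)\le1$, then
\[
\|G\|_\CN\lesssim S(z;J)^2,\qquad\|[G]\|_\CN\lesssim\big(S(z;J)+S(\tilde z;J)\big)\Theta,
\]
where $\Theta=S([z];J)+\|[z]\|_{L^\infty L^2}$.
\end{lemma}

\begin{proof}
Since $\frac5{24}+\frac{19}{48}=\frac{29}{48}$, we have
\begin{equation}\label{bil}
\|fh\|_\CN\le\|f\|_\CA\|h\|_\CK .
\end{equation}
If $|f|\le\alpha_1+\alpha_2r^{-5/12}$, then $|f|^2+K|f|^2\lesssim\alpha_1^2+\alpha_2^2r^{-5/6}$ by \eqref{K12}. Here $\alpha_1^2\in L^1$ and $\alpha_2^2\in L^{24/5}$. Using $2|fg|\le|f|^2+|g|^2$ and homogeneity, we deduce
\begin{equation}\label{tril}
\big\|(|fg|+K|fg|)h\big\|_\CN\lesssim\|f\|_\CB\|g\|_\CB\big(\|h\|_{L^\infty L^2}+\|h\|_\CK\big).
\end{equation}

By \eqref{K12}, the operator $g\mapsto K((w+\tilde w)\cdot g)$ has norm at most $\frac12$ on $\CB$. The functions $K|w|^2$ and $K|\tilde w|^2$ are bounded, so they lie in $\CB$. Hence \eqref{diffw}, also with $\tilde w=0$, and Lemma \ref{L:coord}(2) give
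\[
\|w\|_\CB+\|\nabla w\|_\CK\lesssim S(z;J),\qquad\|[w]\|_\CB+\|\nabla[w]\|_\CK+\|\nabla[w]\|_{L^\infty L^2}\lesssim\Theta .
\]
Now write
\[
G=4a\nabla w-4(K|w|^2)\nabla w+\nabla(|w|^2w).
\]
Apply \eqref{bil} to the first term and \eqref{tril} to the other two, using $\|\nabla w\|_{L^\infty L^2}\lesssim1$. This bounds $G$. Each term of $[G]$ has one factor that is a difference, and at least one other factor that is measured in $\CA$, $\CB$ or $\CK$. This bounds $[G]$.
\end{proof}

Put $y(t)=e^{itH}z(t)$. We say that $u$ is {\it $\delta$-small on $J$} if, for some $t_0\in J$,
\[
m(w(t_0))\le\ep_0\qquad\text{and}\qquad S\big(e^{-itH}y(t_0);J\big)\le\delta .
\]
The energy of such a solution need not be small.

\begin{proposition}\label{P:small}
There is $\delta_0=\delta_0(E_0)>0$ with the following properties.
\begin{enumerate}
\item If $u$ is $\delta$-small on $J$ and $0<\delta\le\delta_0$, then for $t,t'\in J$,
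\[
m(w(t))\le\min(\ep_0,C\delta),\qquad\|y(t)-y(t')\|_2\le C\delta^2 .
\]
\item If $u$ and $\tilde u$ are $\delta_0$-small on $J$, then $\|[z](t)\|_2\le2\|[z](t')\|_2$ for $t,t'\in J$.
\end{enumerate}
The constants do not depend on $J$.
\end{proposition}

\begin{proof}
For an interval $J'\subset J$ containing $t_0$, let $\nu(J')$ be the $\CN$ norm of $G$ on $J'$. By \eqref{Gloc}, it depends continuously on the endpoints of $J'$. Equation \eqref{zeq} and Proposition \ref{P:linear}(2) give $S(z;J')\le\delta+C\nu(J')$.

Suppose that $\nu(J')\le\delta$. For small $\delta_0$ we then have $S(z;J')\le C\delta\le\min(1,\ep_0/2)$. By Lemma \ref{L:coord}(1), if $m(w(t))\le\ep_0$ at some $t\in J'$, then in fact $m(w(t))\le\frac43S(z;J')<\ep_0$. By continuity in $t$, this holds on all of $J'$. Lemma \ref{L:nonlin} now gives $\nu(J')\le C\delta^2\le\delta/2$. A continuity argument in $J'$ shows that $\nu(J)\le C\delta^2$, and (1) follows.

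For (2), the same tools give $\|[G]\|_\CN\lesssim\delta_0(\|[z](t')\|_2+\|[G]\|_\CN)$. So $\|[G]\|_\CN\lesssim\delta_0\|[z](t')\|_2$, and Duhamel's formula finishes the proof.
\end{proof}

\subsection{A scattering criterion}

\begin{proposition}\label{P:criterion}
Let $u$ be a solution in $\CX$ with $\liminf_{t\to\infty}m(w(t))=0$. Then $m(w(t))\to0$, and $y(t)$ converges in $L^2$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Choose $T_n\to\infty$ with $m(w(T_n))\to0$. It suffices to show that
\begin{equation}\label{goal}
\delta_n:=S\big(e^{-itH}z(T_n);[0,\infty)\big)\to0 .
\end{equation}
Indeed, Proposition \ref{P:small}(1) then applies on every $[T_n,T']$ for large $n$, and it gives both conclusions.

Fix $\Lambda\ge1$ and let $D_n=P_{\le\Lambda}\big(Z(T_n)-e^{-iT_nH}Z(0)\big)$. This sequence is bounded in $L^2$ by \eqref{zZ}. We have
\[
z(T_n)=P_{>\Lambda}z(T_n)+P_{\le\Lambda}(z-Z)(T_n)+e^{-iT_nH}P_{\le\Lambda}Z(0)+D_n .
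\]
By Proposition \ref{P:linear}(1), the first term contributes $O(\Lambda^{-1/8})$ to $\delta_n$. The second contributes $o(1)$ by \eqref{zZ}, and the third contributes $o(1)$ by Proposition \ref{P:linear}(4). Since $\Lambda$ is arbitrary, it remains to check that $D_n$ satisfies the hypotheses of Proposition \ref{P:linear}(3).

Duhamel's formula for \eqref{Zeq}, the bound $\|\Pi\|_1\lesssim1$, and \eqref{disp} give, for $t\ge0$,
\begin{equation}\label{past}
\|e^{-itH}P_\lambda D_n\|_\infty\lesssim\lambda\int_t^\infty\min\big(\lambda^3,\lambda_-^{1/2}\tau^{-3/2}\big)\,d\tau .
\end{equation}
For $\lambda\le1$, splitting the integral at $\tau=\lambda^{-5/3}$ yields $\kappa_\lambda(D_n)\lesssim\lambda^{7/3}$.

Now fix $\lambda$ and $L>0$. For $t\ge L$, the right side of \eqref{past} is at most $C_\lambda L^{-1/2}$. To treat $t\le L$, write
\[
z=(2-\Delta)^{1/2}w_1+K^{1/2}|w|^2+i|\nabla|w_2 .
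\]
Since $|w|\le m(w)(1+1/r)$, it follows that $\|P_\lambda z(T_n)\|_\infty\to0$. With \eqref{zZ} and Proposition \ref{P:linear}(4), this gives $\|P_\lambda D_n\|_\infty\to0$. On functions of frequency $\lambda$, the operators $e^{-itH}$ with $0\le t\le L$ are uniformly bounded on $L^\infty$. Therefore $\limsup_n\kappa_\lambda(D_n)\le C_\lambda L^{-1/2}$. Letting $L\to\infty$ proves \eqref{goal}.
\end{proof}

\section{Rigidity of invariant measures}\label{S:rigid}

\subsection{A compact space of solutions}\label{SS:Omega}
Let $\Omega=\Omega(E_0)$ be the set of $u\in C(\R,L^2_{loc})$ that solve \eqref{GP} in distributions and satisfy $u(t)\in\CX$ and $E(u(t))\le E_0$ for all $t$. We give it the topology of locally uniform convergence in $t$ with values in $L^2_{loc}$. No uniqueness theorem for such weak solutions will be needed.

By \eqref{basic}, $u_t=i(\Delta u-qu)$ is bounded in $L^\infty H^{-1}$, uniformly on $\Omega$. The theorems of Rellich and Arzel\`a-Ascoli, with the weak lower semicontinuity of $E$, show that $\Omega$ is compact and metrizable. Time translations act continuously on it.

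Fix a translation invariant Borel probability measure $\mu$ on $\Omega$, and write $\EE$ for integration against $\mu$. All the functionals of $u(t)$ used below are Borel, as one sees by mollifying and truncating in $x$. Their expectations do not depend on $t$, so we omit $t$ from the notation.

We will use the standard Morawetz identity. Let the vector field $\varphi(r)x/r$ belong to $W^{2,\infty}$, and let $D=\varphi'+2\varphi/r$ be its divergence. If $iv_t+\Delta v=F$ with $v\in L^\infty_{loc}H^1$ and $F\in L^1_{loc}L^2$, then
\begin{equation}\label{Mor}
\begin{split}
\frac d{dt}\int\varphi\Im(\bar vv')\,dx=\int\Big[&2\varphi'|v'|^2+\frac{2\varphi}r\big(|\nabla v|^2-|v'|^2\big)-\frac12(\Delta D)|v|^2\\
&+\Re\bar F(2\varphi v'+Dv)\Big]dx .
\end{split}
\end{equation}
This is proved by mollification in $x$, with the third term read as $\frac12\nabla D\cdot\nabla|v|^2$.

\subsection{Regularity of invariant measures}

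\begin{lemma}\label{L:reg}
We have $\EE\|\Delta u\|_{H^1}^2<\infty$. For $\mu$-almost every $u$, both $u_t$ and $\Delta u$ belong to $L^2_{loc}(\R,H^1)$.
\end{lemma}

\begin{proof}
For $0<h\le1$, let $\tilde u(t)=u(t+h)$ and $v=(\tilde u-u)/h$. Then $\|v\|_{H^{-1}}\lesssim1$ and $\|\nabla v\|_2\lesssim1/h$. Hence $\|v\|_{H^1}\lesssim1/h$ and
\begin{equation}\label{interp}
\|v\|_2^2\lesssim\|v\|_{H^1}.
\end{equation}
The function $v$ solves $iv_t+\Delta v=F$, where
\[
F=\gamma_1v+\gamma_2\bar v\in L^\infty L^2,\qquad\gamma_1=|u|^2+|\tilde u|^2-1,\qquad\gamma_2=u\tilde u .
\]
Apply \eqref{Mor} with $\varphi=r(1+r^2/L^2)^{-1/2}$. After an integration by parts, its last term is $-\int\varphi(\gamma_1'|v|^2+\Re\bar\gamma_2'v^2)\,dx$. By \eqref{radSob} and \eqref{basic}, this is bounded by a constant times
\[
\int(r+r^{1/2})(|\nabla u|+|\nabla\tilde u|)|v|^2dx\lesssim\|v\|_2\big\|(r+r^{1/2})v\big\|_\infty\lesssim\|v\|_2\|v\|_{H^1},
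\]
uniformly in $L$ and $h$.

Integrate over $0\le t\le1$ and take expectations. The left side of \eqref{Mor} contributes nothing, by invariance. As $L\to\infty$, $\varphi'$ increases to $1$ and $\Delta D=O(L^{-2})$. So $\EE\|\nabla v\|_2^2\lesssim\EE(\|v\|_2\|v\|_{H^1})$. With \eqref{interp}, this gives
\[
\EE\|v\|_{H^1}^2\lesssim\EE\|v\|_{H^1}^{3/2}+\EE\|v\|_{H^1}.
\]
The left side is finite, so it is bounded independently of $h$.

As $h\to0$, $v(0)$ tends to $i(\Delta u-qu)(0)$ in distributions. Fatou's lemma gives $\EE\|\Delta u-qu\|_{H^1}^2<\infty$, and then \eqref{basic} gives $\EE\|\Delta u\|_2^2<\infty$. Finally,
\begin{equation}\label{Agmon}
\|u\|_\infty^2\lesssim1+\|\Delta u\|_2
\end{equation}
by Agmon's inequality, so that $\|\nabla(qu)\|_2\lesssim1+\|\Delta u\|_2$. This proves the first assertion. The second follows from invariance and Fubini's theorem.
\end{proof}

\subsection{Positivity of the virial}

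\begin{lemma}\label{L:positive}
Let $u\in\CX$, $\Delta u\in H^1$, and $\int r(|u''|^2+q'^2+q^2)\,dx<\infty$. Then the functional \eqref{V} satisfies $V(u)\ge\frac34\int rq^2dx$.
\end{lemma}

\begin{proof}
Write $q=p+q_+$, where $p=\min(q,0)\in[-1,0]$. In this proof integrals are over $(0,\infty)$ with respect to $dr$. We have $V(u)=4\pi(V_-+V_+)$, where
\begin{align*}
V_-&=\int r^3\big(4|u''|^2+6p|u'|^2+3p'^2+p^2(3+2p)\big)-3\int rp^2,\\
V_+&=\int r^3\big(6q_+|u'|^2+3q_+'^2+q_+^2(3+2q_+)\big)-3\int rq_+^2 .
\end{align*}
All the terms are integrable, by the hypothesis and \eqref{basic}. Hardy's inequality $\int rq_+^2\le\int r^3q_+'^2$ gives $V_+\ge3\int r^3q_+^2$.

For $V_-$, integrate the derivative of $r^3p\Re(\bar uu')=\frac12r^3pp'$. This function is integrable and vanishes at $r=0$, so there are no boundary terms. Using also $\int r^2pp'=-\int rp^2$, we get
\[
\int r^3p|u'|^2=-\int r^3p\Re(\bar uu'')-\frac12\int r^3p'^2+\frac32\int rp^2 .
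\]
Therefore
\[
V_-=\int r^3\big(4|u''|^2-6p\Re(\bar uu'')+p^2(3+2p)\big)+6\int rp^2 .
\]
Completing the square,
\[
4|u''|^2-6p\Re(\bar uu'')\ge-\tfrac94p^2|u|^2=-\tfrac94p^2(1+p).
\]
So $V_-\ge\frac14\int r^3p^2(3-p)\ge\frac34\int r^3p^2$.
\end{proof}

\subsection{The truncated identity}
A plain truncation of the weight $r^2$ in \eqref{formal} creates a negative term in $j^2$, which the energy does not control uniformly. We cancel it with a nonlocal correction built from the mass inside a ball. For $R\ge1$, define
\begin{gather*}
\varphi=\frac{r^2}{1+r^2/R^2},\qquad D=\varphi'+\frac{2\varphi}r,\qquad\psi=\frac34\Big(\frac{2\varphi}r-\varphi'\Big)=\frac{3r^3}{2R^2(1+r^2/R^2)^2},\\
Q(r)=\int_0^rq(s)s^2ds,\qquad M_R(u)=\int\Big[\varphi\Im(\bar u'u'')+\Big(\frac32\varphi q-\frac{\psi Q}{r^2}\Big)j\Big]dx .
\end{gather*}
By \eqref{basic} and Hardy's inequality,
\begin{equation}\label{Qbounds}
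|Q|\lesssim r^2,\qquad\|r^{-3}Q\|_2\lesssim\|q\|_2,\qquad\int r(r^{-3}Q)^2dx\le\int rq^2dx .
\end{equation}
The following identity is proved in the Appendix.

\begin{lemma}\label{L:identity}
If $u\in\Omega$ and $u_t,\Delta u\in L^2_{loc}(\R,H^1)$, then $M_R(u(t))$ is locally absolutely continuous, and
\[
\frac d{dt}M_R=\CP_R+\CI_R+\int\CR_R\,dx,
\]
where
\[
\CP_R=\int\varphi'\Big(2|u''|^2+\frac32q'^2+\frac32q^2\Big)dx,\qquad\CI_R=-\int\frac{\psi'Qq}{r^2}\,dx,
\]
and
\begin{align*}
\CR_R={}&(3\varphi'-2\psi)q|u'|^2+\frac12(D-\psi)q^3+\Big(\frac{4\varphi}{r^3}-\frac12\Delta D\Big)|u'|^2-\frac38(\Delta D)q^2\\
&-2\Big(\frac\psi{r^2}\Big)'Q|u'|^2-\frac{\psi'Qq^2}{2r^2}-\psi'qq'-\frac12\Big(\frac{\psi'}{r^2}\Big)'Qq' .
\end{align*}
\end{lemma}

The term $\CI_R$ has the same size as $\CP_R$, so its constant matters.

\begin{lemma}\label{L:Hardy}
For $u\in\CX$, we have $\CI_R\ge-\frac34\int\varphi'q^2dx$.
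\end{lemma}

\begin{proof}
The inequality involves only $q\in L^2$, and both sides scale in the same way. So we may take $R=1$. Since $Q'=r^2q$ and $Q^2\lesssim r^3$,
\[
\CI_1=2\pi\int_0^\infty\Big(\frac{\psi'}{r^2}\Big)'Q^2dr,\qquad\Big(\frac{\psi'}{r^2}\Big)'=-\frac{6r(5-r^2)}{(1+r^2)^4}.
\]
Let $A=\int\varphi'q^2dx$, where $\varphi'=2r(1+r^2)^{-2}$. The Cauchy-Schwarz inequality gives
\[
Q(r)^2\le\frac A{4\pi}\int_0^r\frac{s^2}{\varphi'(s)}\,ds\le\frac A{48\pi}(1+r^2)^3 .
\]
Therefore
\[
\CI_1\ge-\frac A4\int_0^{\sqrt5}\frac{r(5-r^2)}{1+r^2}\,dr=-\frac{6\log6-5}8A\ge-\frac34A .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rigid}]
For fixed $R$, \eqref{Agmon} and \eqref{Qbounds} bound $M_R$, $\CP_R$ and $\CI_R$ by $C_R(1+\|\Delta u\|_2^2)$.

Next, $|\varphi^{(k)}|\lesssim r^{2-k}$ and $|\psi^{(k)}|\lesssim r^{1-k}$ for $k\le3$, uniformly in $R$. Using $r|q|\lesssim1$ and $|Q|\lesssim r^2$, we obtain
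\[
|\CR_R|\lesssim\Big(1+\frac1r\Big)(|u'|^2+q^2)+\big(|q|+r^{-3}|Q|\big)|q'|,
\]
uniformly in $R$. By Hardy's inequality, \eqref{Agmon} and \eqref{Qbounds}, the integral of the right side is at most $C(1+\|\Delta u\|_2^2)$. Its expectation is finite by Lemma \ref{L:reg}.

We may therefore integrate the identity of Lemma \ref{L:identity} over $0\le t\le1$ and take expectations. By invariance,
\begin{equation}\label{balance}
\EE\,\CP_R+\EE\,\CI_R+\EE\int\CR_R\,dx=0 .
\end{equation}
As $R\to\infty$, $\varphi\to r^2$ and $\psi\to0$ pointwise, together with their derivatives. In the limit $D=4r$ and $\Delta D=8/r$. By dominated convergence, the last term in \eqref{balance} tends to the finite number
\[
\EE\int\Big(6rq|u'|^2+2rq^3-\frac{3q^2}r\Big)dx .
\]

Lemma \ref{L:Hardy} gives $\CP_R+\CI_R\ge\frac12\CP_R$, so $\EE\,\CP_R$ stays bounded. Since $\varphi'=2r(1+r^2/R^2)^{-2}$ increases to $2r$, monotone convergence yields
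\begin{equation}\label{decay}
\lim_{R\to\infty}\EE\,\CP_R=\EE\int r\big(4|u''|^2+3q'^2+3q^2\big)dx<\infty .
\end{equation}
The integrand of $\CI_R$ tends to zero pointwise, and it is bounded by $Cr|q|\,r^{-3}|Q|$. By \eqref{Qbounds} and \eqref{decay}, this majorant is integrable with respect to $dx\,d\mu$. Hence $\EE\,\CI_R\to0$.

Thus \eqref{balance} becomes $\EE\,V(u)=0$. By \eqref{decay}, Lemma \ref{L:positive} applies almost surely, and it shows that $q(0)=0$ almost surely. Then $V(u)=4\int r|u''|^2dx$, so $u''(0)=0$ almost surely. Since $u(0)-1\in\dot H^1$, this means $u(0)=1$. By invariance the same holds at all rational times, and by continuity $u\equiv1$.
\end{proof}

\begin{corollary}\label{C:mean}
Every solution in $\CX$ satisfies $\lim_{T\to\infty}\frac1T\int_0^Tm(w(t))\,dt=0$.
\end{corollary}

\begin{proof}
We use the Krylov-Bogolyubov argument. Let $\mu_T$ be the average over $s\in[0,T]$ of the Dirac masses at $u(\cdot+s)\in\Omega$. As $T\to\infty$, every weak limit point of $\mu_T$ is invariant. So $\mu_T$ converges to the Dirac mass at $1$. By \eqref{mcompact}, the function $u\mapsto m(u(0)-1)$ is continuous on $\Omega$, and the claim follows.
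\end{proof}

\section{Asymptotic completeness}\label{S:complete}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Corollary \ref{C:mean} and Proposition \ref{P:criterion}, $m(w(t))\to0$, and $y(t)$ tends to some $z_+\in L^2_{\rad}$. Define real functions $a_+,b_+$ by
\[
(2-\Delta)^{1/2}a_++i|\nabla|b_+=e^{-itH}z_+ .
\]
They solve \eqref{lin}, and $\|(a-a_+,b-b_+)(t)\|_{X_1}\to0$. Lemma \ref{L:coord}(1) now gives \eqref{scat}. Since $E$ is conserved, \eqref{scat} implies $E(u)=\frac12\|z_+\|_2^2$, which is the stated energy identity. Uniqueness follows from the conservation of energy for \eqref{lin}. For negative times, apply the result to $\bar u(-t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:breather}]
Since $m(w(t))\to0$, the only possible limit point of the orbit in $\CX$ is $1$. Hence $E(u)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:wave}]
We must show that $\Sigma:u(0)\mapsto z_+$ is a homeomorphism from $\CX$ onto $L^2_{\rad}$. In each step the energies are bounded by some $E_0$, and $\delta_0=\delta_0(E_0)$.

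\medskip\noindent{\it Step 1. $\Sigma$ is continuous.}
Let $u_n(0)\to u(0)$. By Proposition \ref{P:linear}(1),(4), we can fix $T$ with
\[
m(w(T))<\ep_0,\qquad S\big(e^{-itH}y(T);[T,\infty)\big)<\delta_0 .
\]
By continuity of the flow, $u_n$ satisfies the same inequalities for large $n$. Proposition \ref{P:small}(2) on $[T,T']$, with $T'\to\infty$, gives
\[
\|\Sigma u_n(0)-\Sigma u(0)\|_2\le2\|z_n(T)-z(T)\|_2\to0 .
\]

\medskip\noindent{\it Step 2. The range of $\Sigma$ is dense.}
Let $f\in L^2_{\rad}$. Then $\delta_n=S(e^{-itH}f;[n,\infty))\to0$. For large $n$, Lemma \ref{L:coord}(3) provides a solution $u_n$ with $y_n(n)=f$, $m(w_n(n))\le\ep_0$ and $E(u_n)\lesssim\|f\|_2^2$. Proposition \ref{P:small}(1) gives $\|\Sigma u_n(0)-f\|_2\lesssim\delta_n^2$.

\medskip\noindent{\it Step 3. If $\Sigma u_n(0)\to f$, then $u_n(0)$ converges.}
The energies are bounded, by the energy identity. Fix $T$ with $S(e^{-itH}f;[T,\infty))\le\delta_0/2$. For large $n$, and for all $T'$ large enough depending on $n$, we have $m(w_n(T'))\le\ep_0$ and $y_n(T')$ is close to $f$. So $u_n$ is $\delta_0$-small on $[T,T']$, with $t_0=T'$. Proposition \ref{P:small} with $T'\to\infty$ yields, for large $n$ and $k$,
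\[
m(w_n(T))\le\ep_0,\qquad\|z_n(T)-z_k(T)\|_2\le2\|\Sigma u_n(0)-\Sigma u_k(0)\|_2 .
\]
By Lemma \ref{L:coord}(2), $u_n(T)$ is a Cauchy sequence in $\CX$. It therefore converges, and so does $u_n(0)$.

\medskip
The three steps together show that $\Sigma$ is onto. Step 3, applied to an alternating sequence, shows that it is injective. Steps 1 and 3 then show that its inverse is continuous.
\end{proof}

\appendix
\section{}

We prove Lemma \ref{L:identity}. Its hypotheses imply that $\nabla u\in C(\R,H^1)\cap L^2_{loc}H^2$ and $u\in C(\R,L^\infty)$. They also imply that $q$, $j$ and $\psi Q/r^2$ belong to $H^1_{loc}(\R,L^2)$. The field $\varphi x/r$ lies in $W^{2,\infty}$. These facts justify the computations below. All integrals are with respect to $dx$, and we repeatedly use $\int\varphi f'=-\int Df$.

\medskip\noindent{\bf The leading term.}
Apply \eqref{Mor} to $v=\p_ku$, for which $F=(x_k/r)(qu'+q'u)$, and sum over $k$. We have
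\[
\sum_k|(\p_ku)'|^2=|u''|^2,\qquad\sum_k|\nabla\p_ku|^2=|u''|^2+\frac2{r^2}|u'|^2 .
\]
Since $2\Re(\bar uu'')=q''-2|u'|^2$, the terms containing $F$ add up to
\[
\int q\big(\varphi(|u'|^2)'+D|u'|^2\big)+\int q'\Big(\varphi\big(q''-2|u'|^2\big)+\frac12Dq'\Big)=-3\int\varphi q'|u'|^2 .
\]
Hence
\begin{equation}\label{A1}
\frac d{dt}\int\varphi\Im(\bar u'u'')=\int\Big[2\varphi'|u''|^2+\Big(\frac{4\varphi}{r^3}-\frac12\Delta D\Big)|u'|^2-3\varphi q'|u'|^2\Big].
\end{equation}

\medskip\noindent{\bf The term $\varphi qj$.}
In radial form, \eqref{laws} says that $q_t=-2(j'+2j/r)$ and that, for radial $W$,
\begin{equation}\label{A2}
\int Wj_t=\int\Big[2W'|u'|^2+\Big(W'+\frac{2W}r\Big)\Big(q+\frac12q^2-\frac12\Delta q\Big)\Big].
\end{equation}
The first law gives $\int\varphi q_tj=\int(\varphi'-2\varphi/r)j^2$. In \eqref{A2} take $W=\varphi q$, so that $W'+2W/r=\varphi q'+Dq$. Integrations by parts give
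\begin{align*}
\int(\varphi q'+Dq)\Big(q+\frac12q^2\Big)&=\int D\Big(\frac12q^2+\frac13q^3\Big),\\
-\frac12\int(\varphi q'+Dq)\Delta q&=\int\Big[\Big(\frac34\varphi'+\frac\varphi{2r}\Big)q'^2-\frac14(\Delta D)q^2\Big].
\end{align*}
Since $\frac32(\varphi'-2\varphi/r)=-2\psi$, we arrive at
\begin{equation}\label{A3}
\begin{split}
\frac32\frac d{dt}\int\varphi qj=\int\Big[&-2\psi j^2+3\varphi q'|u'|^2+3\varphi'q|u'|^2+D\Big(\frac34q^2+\frac12q^3\Big)\\
&+\Big(\frac98\varphi'+\frac{3\varphi}{4r}\Big)q'^2-\frac38(\Delta D)q^2\Big].
\end{split}
\end{equation}
The terms $\pm3\varphi q'|u'|^2$ in \eqref{A1} and \eqref{A3} cancel. This is the cancellation inherited from the one dimensional equation.

\medskip\noindent{\bf The nonlocal correction.}
We have $Q_t=-2r^2j$. In \eqref{A2} take $W=\psi Q/r^2$, for which
\[
W'=\psi q+\Big(\frac\psi{r^2}\Big)'Q,\qquad W'+\frac{2W}r=\psi q+\frac{\psi'Q}{r^2}.
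\]
Integrating the term with $\Delta q$ by parts once, we find
\begin{equation}\label{A4}
\begin{split}
-\frac d{dt}\int\frac{\psi Q}{r^2}j=\int\Big[&2\psi j^2-2\psi q|u'|^2-2\Big(\frac\psi{r^2}\Big)'Q|u'|^2-\Big(\psi q+\frac{\psi'Q}{r^2}\Big)\Big(q+\frac12q^2\Big)\\
&-\frac12\psi q'^2-\psi'qq'-\frac12\Big(\frac{\psi'}{r^2}\Big)'Qq'\Big].
\end{split}
\end{equation}

Finally, add \eqref{A1}, \eqref{A3} and \eqref{A4}. The terms in $j^2$ cancel, and the definition of $\psi$ gives
\[
\frac34D-\psi=\frac32\varphi',\qquad\frac98\varphi'+\frac{3\varphi}{4r}-\frac12\psi=\frac32\varphi' .
\]
These are the coefficients of $q^2$ and $q'^2$ in $\CP_R$. The remaining terms are those of $\CI_R$ and $\CR_R$. \qed

\begin{thebibliography}{99}

\bibitem{BR} N. G. Berloff and P. H. Roberts, Motions in a Bose condensate: X. New results on the stability of axisymmetric solitary waves of the Gross-Pitaevskii equation, \emph{J. Phys. A} 37 (2004), 11333--11351.

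\bibitem{C} S. Chatterjee, Invariant measures and the soliton resolution conjecture, \emph{Comm. Pure Appl. Math.} 67 (2014), 1737--1842.

\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001), 409--425.

\bibitem{DM} B. Dodson and J. Murphy, A new proof of scattering below the ground state for the 3D radial focusing cubic NLS, \emph{Proc. Amer. Math. Soc.} 145 (2017), 4859--4867.

\bibitem{GaP} T. Gallay and D. Pelinovsky, Orbital stability in the cubic defocusing NLS equation: II. The black soliton, \emph{J. Differential Equations} 258 (2015), 3639--3660.

\bibitem{G} P. G\'erard, The Cauchy problem for the Gross-Pitaevskii equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006), 765--779.

\bibitem{GHN} Z. Guo, Z. Hani and K. Nakanishi, Scattering for the 3D Gross-Pitaevskii equation, \emph{Comm. Math. Phys.} 359 (2018), 265--295; arXiv:1611.08320.

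\bibitem{GNT1} S. Gustafson, K. Nakanishi and T.-P. Tsai, Scattering for the Gross-Pitaevskii equation, \emph{Math. Res. Lett.} 13 (2006), 273--285.

\bibitem{GNT2} S. Gustafson, K. Nakanishi and T.-P. Tsai, Global dispersive solutions for the Gross-Pitaevskii equation in two and three dimensions, \emph{Ann. Henri Poincar\'e} 8 (2007), 1303--1331.

\bibitem{GNT3} S. Gustafson, K. Nakanishi and T.-P. Tsai, Scattering theory for the Gross-Pitaevskii equation in three dimensions, \emph{Commun. Contemp. Math.} 11 (2009), 657--707; arXiv:0803.3208.

\bibitem{HM} J. Holmer and N. Malik, Direct virial estimates and asymptotic stability of gray solitons, arXiv:2611.40174.

\bibitem{JLZ} J. Jin, Z. Lin and C. Zeng, Invariant manifolds of traveling waves of the 3D Gross-Pitaevskii equation in the energy space, arXiv:1711.07619.

\bibitem{JR} C. A. Jones and P. H. Roberts, Motions in a Bose condensate: IV. Axisymmetric solitary waves, \emph{J. Phys. A} 15 (1982), 2599--2619.

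\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998), 955--980.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Oscillatory integrals and regularity of dispersive equations, \emph{Indiana Univ. Math. J.} 40 (1991), 33--69.

\bibitem{KM} S. Klainerman and M. Machedon, Space-time estimates for null forms and the local existence theorem, \emph{Comm. Pure Appl. Math.} 46 (1993), 1221--1268.

\bibitem{KW} D. S. Kurtz and R. L. Wheeden, Results on weighted norm inequalities for multipliers, \emph{Trans. Amer. Math. Soc.} 255 (1979), 343--362.

\bibitem{LS} J.-E. Lin and W. A. Strauss, Decay and scattering of solutions of a nonlinear Schr\"odinger equation, \emph{J. Funct. Anal.} 30 (1978), 245--263.

\bibitem{LWZ} Z. Lin, Z. Wang and C. Zeng, Stability of traveling waves of nonlinear Schr\"odinger equation with nonzero condition at infinity, \emph{Arch. Ration. Mech. Anal.} 222 (2016), 143--212.

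\bibitem{M} M. Mari\c{s}, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, \emph{Ann. of Math.} 178 (2013), 107--182.

\bibitem{T} T. Tao, On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation, \emph{Dyn. Partial Differ. Equ.} 1 (2004), 1--48.

\bibitem{ZS} V. E. Zakharov and A. B. Shabat, Interaction between solitons in a stable medium, \emph{Soviet Phys. JETP} 37 (1973), 823--828.

\end{thebibliography}

\end{document}
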